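\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Exc}{\mathcal E}
\newcommand{\Capa}{\operatorname{Cap}}

\begin{document}

\title[Polar sets of dynamical percolation]
{The polar sets of dynamical percolation\\ in the plane, in wedges and in cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Critical dynamical percolation on the triangular lattice has exceptional times at
which infinite paths appear. We show that the probability that a given compact set
contains such a time is comparable to an explicit capacity of the set, for any
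prescribed colours of the paths. The result extends to paths of alternating colours
in wedges and cones, where it shows that the upper bounds of Schramm and Steif for
the dimension of the exceptional times are sharp.
\end{abstract}

\maketitle

\noindent{\it MSC 2020}: Primary 60K35; Secondary 60J45, 28A78.\\
{\it Keywords}: Dynamical percolation, exceptional times, capacity, polar set,
arm events, noise sensitivity, Hausdorff dimension.

\section{Introduction and statement of the results}

Let $(\omega_t\colon t\ge0)$ be critical dynamical site percolation on a graph~$G$:
each site is open or closed with probability $1/2$ and is resampled at rate one,
independently of all other sites. For $G$ we take the triangular lattice~$\T$, a
wedge or a cone. The \emph{wedge} $W_\theta$, for $\theta>0$, consists of the sites
with argument in $[0,\theta]$ in the lift of $\T$ to the universal cover of
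$\mathbb C\setminus\{0\}$. If $\theta$ is a multiple of $\pi/3$, gluing its two sides
gives the \emph{cone}~$C_\theta$. We fix a sequence $\sigma$ of $k\ge1$ colours, open
or closed. It is arbitrary in the plane and alternating in a wedge or cone, so that in
a cone $k$ is one or even. The \emph{exceptional set} $\Exc$ consists of the times
$t\in[0,1]$ at which $\omega_t$ has $k$ disjoint infinite monochromatic paths whose
colours, read anticlockwise, are given by~$\sigma$. A fixed time is almost surely not
exceptional.

The model was introduced by H\"aggstr\"om, Peres and Steif~\cite{HPS}, and
independently by Benjamini. Schramm and Steif~\cite{SS} proved that the triangular
lattice has times with an infinite open path, and Garban, Pete and
Schramm~\cite{GPS} showed that these form a set of Hausdorff dimension $31/36$. Their
method needs a monotone event. Tassion and Vanneuville~\cite{TV} removed this
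restriction in the plane and the half-plane, and found the dimensions $2/3$ and $1/9$
for two and three paths which are not all of one colour. For wedges it was shown
in~\cite{SS} that
\begin{equation}\label{ssbounds}
1-\frac{4k(k+1)\pi}{3\theta}\le\dim\Exc\le 1-\frac{2k(k+1)\pi}{9\theta},
\end{equation}
and similar bounds were given for cones. They locate the angle at which exceptional
times appear only up to a factor of six.

A finer question than that of the dimension is \emph{which} sets of times are polar,
that is, almost surely disjoint from~$\Exc$. On trees this is answered by a capacity
criterion, see Khoshnevisan~\cite{Kh} and the references there. On the lattice, the
known moment estimates give one sufficient condition in terms of capacity and one
necessary condition in terms of Hausdorff measure, and these do not match. Our main
result closes this gap.

To state it, let $|x|$ be the graph distance in $\T$ from the origin to the projection
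of a site $x\in G$. For integers $r<R$ let $G(r,R)=\{x\in G\colon r\le|x|\le R\}$. An
\emph{arm} is a monochromatic path in $G(r,R)$ from level $r$ to level $R$, meeting
these levels only at its ends. Let $A(r,R)$ be the event that there are $k$ disjoint
arms with colour sequence~$\sigma$. We put $A(r,\infty)=\bigcap_R A(r,R)$, let $A(r,R)$
be the sure event if $R\le r$, and write $\alpha(r,R)=\prob(A(r,R))$. Throughout,
$r\ge r_0$ for a sufficiently large $r_0=r_0(G,\sigma)$. Let $\beta(n)$ be the
probability that four paths of alternating colours cross the Euclidean annulus with
radii $2$ and $n$ in~$\T$, with $\beta(n)=1$ for $n<4$, and put
$$\lambda(n)=n^2\beta(n),\qquad \rho(t)=\min\{n\ge r\colon t\lambda(n)\ge1\},
\qquad\rho(0)=\infty .$$
We define a kernel and the associated capacity by
$$\varphi_R(t)=\frac1{\alpha(r,R\wedge\rho(|t|))},\qquad
\Capa_R(K)=\Big(\inf_\mu\iint\varphi_R(s-t)\,\mu(ds)\,\mu(dt)\Big)^{-1},$$
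where the infimum is over all probability measures on~$K$.

\begin{theorem}\label{main}
There are constants $c_1,c_2>0$, depending only on $G$, $\sigma$ and $r$, such that for
all $r<R\le\infty$ and all compact $K\subset[0,1]$,
$$c_1\Capa_R(K)\le\prob\big(\omega_t\in A(r,R)\mbox{ for some }t\in K\big)
\le c_2\Capa_R(K).$$
Moreover, $\Exc\cap K$ is almost surely nonempty if $\Capa_\infty(K)>0$, and almost
surely empty otherwise.
\end{theorem}

In the plane and the half-plane the lower bound follows from~\cite{TV} by the second
moment method. To our knowledge the upper bound is new even for one open path in the
plane. In wedges and cones the theorem shows that the upper bounds of Schramm and Steif
give the true dimension.

\begin{theorem}\label{wedge}
Almost surely,
$$\dim\Exc=\begin{cases}
1-2k(k+1)\pi/(9\theta)&\mbox{in $W_\theta$, for $k\ge1$,}\\
1-5\pi/(18\theta)&\mbox{in $C_\theta$, for $k=1$,}\\
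1-2(k^2-1)\pi/(9\theta)&\mbox{in $C_\theta$, for even $k$,}
\end{cases}$$
if the right hand side is positive, and $\Exc$ is empty if it is negative.
\end{theorem}

The monotone case $k=1$ is within the scope of the method of~\cite{GPS}, and the plane
and half-plane are covered by~\cite{SS,GPS,TV}. The following consequences of
Theorem~\ref{main} cannot be read off from any dimension.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] Exceptional times exist if and only if
$$\sum_{n>r}\frac1{n^3\,\beta(n)\,\alpha(r,n)}<\infty .$$
\item[(b)] A compact set $K\subset[0,1]$ contains a time at which $\T$ has both an
infinite open and an infinite closed cluster if and only if $K$ has positive Riesz
capacity of order~$1/3$. The same holds with order $4/9$ for an infinite open cluster
in the half-plane, and with order $8/9$ for two disjoint infinite open paths together
with an infinite closed path in~$\T$.
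\end{itemize}
All events in this statement have probability zero or one.
\end{corollary}

\begin{remark}
We do not decide whether there are exceptional times at the critical angle itself,
where the formula in Theorem~\ref{wedge} gives zero. Corollary~\ref{cor}(a) reduces
this to a question about static percolation. As $\beta(n)$ is of order $n^{-5/4}$
by~\cite{DGLZ}, there are none if $\alpha(r,n)=O(n^{-3/4}\log n)$ at that angle.
\end{remark}

The usual proof of an upper bound as in Theorem~\ref{main} stops the process when it
first hits the target and bounds the expected number of later hits from below. Here
this would require control of the configuration at the first exceptional time, and
there is no reason for that configuration to be typical. We avoid it by taking a
Fourier transform in time and testing against a family of orthogonal functions, each
of which is constant on the arm event. The next section explains this and states the
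decorrelation estimate on which it rests, see Theorem~\ref{dec}. The final section
contains the complete proofs.

\section{Proof of Theorem~\ref{main}: Framework and ideas.}

We write $+1$ for open and $-1$ for closed. A function $f$ of finitely many sites has
an expansion $f=\sum_S\hat f(S)\chi_S$ in the orthonormal basis
$\chi_S(\omega)=\prod_{x\in S}\omega(x)$. The transition semigroup of the process
satisfies $P_t\chi_S=e^{-t|S|}\chi_S$, so that for real $f$,
\begin{equation}\label{walsh}
\E[f(\omega_0)f(\omega_t)]=\sum_S e^{-t|S|}\hat f(S)^2 .
\end{equation}
In particular, $\pi_t(r,R):=\prob(\omega_0,\omega_t\in A(r,R))$ decreases in $t$ from
$\alpha(r,R)$ to $\alpha(r,R)^2$.

By the Russo--Seymour--Welsh theorem we can fix an integer $\Lambda\ge8$ with
$\alpha(s+1,\Lambda s)\le\frac12$ for all $s\ge r_0$. Put
$$R_l=\Lambda^lr,\qquad\alpha_l=\alpha(r,R_l),\qquad
\lambda_0=1,\qquad\lambda_l=\lambda(R_l)\ \mbox{ for }l\ge1 .$$
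One should think of $\lambda_l$ as the rate at which crossings of size $R_l$ change.
Theorem~\ref{main} will follow once we have found constants $C$ and $m$ with the
following two properties.
\begin{itemize}
\item[(i)] For all $n\ge0$ and $t\in[0,1]$ we have
$\pi_t(r,R_n)\le C\,\alpha_n^2\,\varphi_{R_n}(t)$.
\item[(ii)] There are real functions $g_0=1,g_1,g_2,\ldots$ such that $g_l$ depends only
on the sites of $G(r,R_{l+m})$ and equals one on $A(r,R_{l+m})$, the supports
$\{S\colon\hat g_l(S)\ne0\}$ are pairwise disjoint, and
\begin{equation}\label{norms}
\sum_S(1+|S|)\,\hat g_l(S)^2\le C\,\alpha_l\lambda_l,\qquad
\sum_S\frac{\hat g_l(S)^2}{1+|S|}\le C\,\frac{\alpha_l}{\lambda_l}.
\end{equation}
\end{itemize}
Property~(i) is a second moment estimate and gives the lower bound. Property~(ii) says
that $g_l$ behaves like an eigenfunction with eigenvalue $\lambda_l$ and squared
norm~$\alpha_l$. Any probability density which vanishes off $A(r,R_n)$ has inner product
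one with each of the orthogonal functions $g_0,\ldots,g_{n-m}$. It is therefore forced
to carry spectral weight on each of these scales. This applies to the density of the
configuration at the first hitting time, whatever that may be, and gives the upper
bound.

The obvious candidate for $g_l$ is the indicator of $A(r,R_l)$, but this has too much
weight on small sets~$S$. We multiply it by \emph{centred} indicators of arms in the
next $m$ annuli. Let
\begin{equation}\label{gdef}
X_i=\frac{\one_{A(R_{i-1}+1,R_i)}-p_i}{1-p_i},\qquad
g_l=\one_{A(r,R_l)}\,X_{l+1}\cdots X_{l+m}\quad\mbox{for }l\ge1,
\end{equation}
where $p_i=\alpha(R_{i-1}+1,R_i)$. The new factors are equal to one on the arm event.
Each of them decorrelates like a small negative power of $t\lambda_l$, and as they are
independent these powers add up. For large $m$ the decay is integrable, which is what
the second bound in~\eqref{norms} asks for. The estimate needed for this, and for~(i),
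is the following. Recall that a site is \emph{pivotal} for an event if changing its
colour changes the indicator of the event.

\begin{theorem}\label{dec}
There are constants $C$ and $M$, depending only on $G$ and $\sigma$, such that for all
$r\ge r_0$ and $4r\le R<\infty$,
\begin{equation}\label{infl}
\sum_x\prob\big(x\mbox{ is pivotal for }A(r,R)\big)\le C\,\alpha(r,R)\,\lambda(R),
\end{equation}
and, for all $t\in(0,1]$ with $t\lambda(r)\ge M$,
\begin{equation}\label{decor}
\pi_t(r,R)\le\big(1+C\,(t\lambda(r))^{-1/40}\big)\,\alpha(r,R)^2 .
\end{equation}
\end{theorem}

In the plane and the half-plane, the bound $\pi_t(r,R)\le C\alpha(r,R)^2$ is due to
Tassion and Vanneuville~\cite{TV}. We take from them the case of four alternating arms
in the plane, and also the idea, modelled on Kesten~\cite{Ke}, of differentiating $\pi_t$
and splitting the arm event at the scale of a pivotal site. Their argument uses
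quasi-multiplicativity of $\pi_t$. We replace this by an induction on the width of the
annulus, so that only static estimates are needed in wedges and cones.

\section{Proof of Theorem~\ref{main}: Details.}

The positive constants $c,C$ may change from line to line, and $\asymp$ denotes equality
up to such constants. They depend on $G$ and~$\sigma$. In Sections~\ref{s:cap},
\ref{s:test} and~\ref{s:01} they may also depend on~$r$.

We first list the results that we quote. The static arm probabilities satisfy, for
$r_0\le r\le s\le R$,
\begin{equation}\label{qm}
\alpha(r,R)\asymp\alpha(r,s)\,\alpha(s,R),\qquad\alpha(r,2r)\ge c,\qquad
\alpha(r,R)\le C\,(r/R)^c,
\end{equation}
see~\cite{Ke,No} for the plane and~\cite{SS}, in particular its appendix, for wedges and
cones. As a consequence, the shape of the annuli affects $\alpha$ only by a bounded
factor. For alternating colours we have $\alpha(r,n)=n^{-\xi+o(1)}$ with
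\begin{equation}\label{xi}
\xi=\frac{\pi k(k+1)}{6\theta},\qquad\xi=\frac{5\pi}{24\theta},\qquad
\xi=\frac{\pi(k^2-1)}{6\theta},
\end{equation}
respectively, in the three cases of Theorem~\ref{wedge}, see~\cite{LSW,SW,SS}. In the
plane, $k$ arms which are not all of one colour have exponent $(k^2-1)/12$,
see~\cite{SW,No}.

Let $Q(u,v)$ be the set of sites of $\T$ whose Euclidean distance from a given centre lies
in $[u,v)$, and put $\eta=1/10$. Then, for $1\le u\le v$,
\begin{equation}\label{four}
c\,(u/v)^{2-\eta}\le\beta(v)/\beta(u)\le C\,(u/v)^{1+\eta},
\end{equation}
and, for any half-plane $H$ whose boundary is within distance $u$ of the centre,
\begin{equation}\label{arms}
\begin{aligned}
\prob\big(\mbox{an arm crosses }Q(u,v)\big)&\le C\,(u/v)^{\eta},\\
\prob\big(\mbox{three alternating arms cross }Q(u,v)\cap H\big)&\le C\,(u/v)^{1+3\eta},\\
\prob\big(\mbox{six disjoint arms, of both colours, cross }Q(u,v)\big)
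&\le C\,(u/v)^{2+3\eta}.
\end{aligned}
\end{equation}
These are weakened forms of the usual uniform estimates with exponents $5/4$, $5/48$, $3/2$
and $35/12$. For the three arms we have used that $H$ lies in a lattice wedge of angle
$4\pi/3$ with apex within distance $Cu$ of the centre. From~\eqref{four} and the
monotonicity of $\beta$,
\begin{equation}\label{lam}
c\,(v/u)^\eta\,\lambda(u)\le\lambda(v)\le(v/u)^2\,\lambda(u).
\end{equation}

The only dynamical input is the following theorem from \cite[Section~1.2]{TV}. Resample
each site of $\T$ with probability $p$, and let
$v\ge u\ge\min\{n\colon p\lambda(n)\ge1\}$. Then the probability that four alternating arms
cross from radius $u$ to radius $v$, both before and after resampling, is at most a
constant times the square of the static probability.

Let $q_t(d)$ be the probability that four alternating arms cross $Q(2,d)$ in both $\omega_0$
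and $\omega_t$, with $q_t(d)=1$ for $d<4$. Then
\begin{equation}\label{tv}
q_t(d)\le C\,\beta(d)^2/\beta(v)\qquad\mbox{whenever $v\le d$ and $t\lambda(v)\ge1$.}
\end{equation}
Indeed, $p=1-e^{-t}\ge c/\lambda(v)$, so by~\eqref{lam} the theorem applies between the radii
$Cv$ and~$d$. Inside radius $v$ we use the static bound $\beta(v)$. If $d\le Cv$, the bound
$q_t(d)\le\beta(d)$ suffices.

The main step of the proof is the following lemma.

\begin{lemma}\label{key}
Properties {\rm(i)} and {\rm(ii)} hold, with $m=80$ and the functions~\eqref{gdef}.
\end{lemma}

In Section~\ref{s:cap} we deduce the hitting estimates from this lemma, and in
Section~\ref{s:test} we deduce the lemma from Theorem~\ref{dec}. That theorem is proved in
Sections~\ref{s:dec} and~\ref{s:piv}. The almost sure statements follow in
Section~\ref{s:01}.

\subsection{From test functions to capacities.}\label{s:cap}
We first replace the kernel by a sum of exponentials. Let
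$$\psi_n(t)=\sum_{l=0}^{(n-m)\vee0}\frac{e^{-\lambda_l|t|}}{\alpha_l},\qquad
I_n(\mu)=\iint\psi_n(s-t)\,\mu(ds)\,\mu(dt),\qquad 0\le n\le\infty,$$
and let $I_n(K)$ be the infimum of $I_n(\mu)$ over the probability measures on~$K$.

\begin{lemma}\label{kernel}
We have $\psi_n(t)\asymp\varphi_{R_n}(t)$, uniformly in $0\le n\le\infty$ and $t\in[0,1]$.
\end{lemma}

\begin{proof}
It suffices to treat finite~$n$. Let $j$ be the least index with
$R_j\ge R_n\wedge\rho(t)$, so that $\varphi_{R_n}(t)\asymp1/\alpha_j$ by~\eqref{qm}. The terms
with $l\le j$ sum to at most $C/\alpha_j$, again by~\eqref{qm}. Terms with $l>j$ occur only if
$R_j\ge\rho(t)$. They satisfy $t\lambda_l\ge c\Lambda^{\eta(l-j)}$ and
$1/\alpha_l\le C^{l-j}/\alpha_j$, and so also sum to at most $C/\alpha_j$. For the lower bound
take the term $l=(j-m)\vee0$, which has $t\lambda_l\le1$ and $\alpha_l\le C\alpha_j$.
\end{proof}

The next proof starts with the classical first entrance inequality, as used for example
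in~\cite{BPP}, and then brings in property~(ii).

\begin{lemma}\label{upper}
For all finite $n$ and all compact $K\subset[0,1]$,
$$\prob\big(\omega_t\in A(r,R_n)\mbox{ for some }t\in K\big)\le C/I_n(K).$$
\end{lemma}

\begin{proof}
We restrict the process to $G(r,R_n)$, where it is a finite reversible Markov chain with
right continuous paths. Choose a countable dense subset of $K$ which includes all points of
$K$ that are isolated from the right. If the event occurs at a time in $K$, it occurs at a
time in this subset. We may therefore assume that $K=\{t_1<\cdots<t_N\}$ is finite.

Let $T$ be the first time in $K$ at which $A(r,R_n)$ occurs, and $p=\prob(T<\infty)$. Put
$$h_j(\omega)=\prob(T=t_j\mid\omega_{t_j}=\omega),\qquad
\nu=\sum_j\prob(T=t_j)\,\delta_{t_j}.$$
Then $h_j$ is nonnegative, vanishes off $A(r,R_n)$, and has mean $\nu\{t_j\}$. For $i\le j$, the
Markov property and reversibility give
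$\prob(T=t_i\mid\omega_{t_j}=\omega)=P_{t_j-t_i}h_i(\omega)$. Hence
$\sum_{i\le j}P_{t_j-t_i}h_i\le1$ for each~$j$. We multiply by $h_j$, take expectations and sum
over~$j$. As all terms are nonnegative, this yields
\begin{equation}\label{entrance}
\sum_{i,j}e^{-|t_i-t_j|}\,\E\big[h_j\,P_{|t_i-t_j|}h_i\big]\le2p .
\end{equation}
Write $a_S=1+|S|$ and, for real $y$, $H_y=\sum_je^{\mathrm iyt_j}h_j$. By the identity
\begin{equation}\label{cauchy}
e^{-a|t|}=\frac1\pi\int_{-\infty}^\infty\frac{a}{a^2+y^2}\,e^{\mathrm iyt}\,dy,
\end{equation}
the left hand side of~\eqref{entrance} equals
$$\frac1\pi\int_{-\infty}^\infty\sum_S\frac{a_S}{a_S^2+y^2}\,|\hat H_y(S)|^2\,dy .$$

Now let $l\le(n-m)\vee0$. The function $H_y$ vanishes off $A(r,R_n)$, and $g_l=1$ on this event.
Therefore
$$\int e^{\mathrm iyt}\,\nu(dt)=\E[H_y]=\E[H_y\,g_l]=\sum_S\hat H_y(S)\,\hat g_l(S).$$
By~\eqref{norms} we have
$\sum_S(a_S+y^2/a_S)\,\hat g_l(S)^2\le C\alpha_l(\lambda_l+y^2/\lambda_l)$. The Cauchy--Schwarz
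inequality thus gives
$$\frac1{\alpha_l}\,\frac{\lambda_l}{\lambda_l^2+y^2}\,
\Big|\int e^{\mathrm iyt}\,\nu(dt)\Big|^2
\le C\sum_{S\colon\hat g_l(S)\ne0}\frac{a_S}{a_S^2+y^2}\,|\hat H_y(S)|^2 .$$
The ranges of summation for different $l$ are disjoint. Summing over $l$, integrating over $y$,
and using \eqref{cauchy} and~\eqref{entrance}, we obtain $I_n(\nu)\le Cp$. Since $\nu$ has total
mass $p$, we also have $I_n(\nu)\ge p^2I_n(K)$, and the lemma follows.
\end{proof}

For the matching lower bound let $Z_n=\{t\in[0,1]\colon\omega_t\in A(r,R_n)\}$, and let $\mu$ be a
probability measure on~$K$. Then $\mu(Z_n)$ has mean $\alpha_n$, and by~(i) and
Lemma~\ref{kernel} its second moment is at most $C\alpha_n^2I_n(\mu)$. Hence
$\prob(\mu(Z_n)>0)\ge c/I_n(\mu)$. Together with Lemma~\ref{upper},
\begin{equation}\label{finite}
\prob(Z_n\cap K\ne\emptyset)\asymp1/I_n(K)\asymp\Capa_{R_n}(K).
\end{equation}
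Any finite $R$ lies between two consecutive radii $R_n$, whose kernels are comparable
by~\eqref{qm}. This proves the estimate of Theorem~\ref{main} for $R<\infty$.

To treat $R=\infty$ we let $n\to\infty$ in~\eqref{finite}. First,
$I_n(K)\uparrow I_\infty(K)$. Indeed, the kernels $\psi_n$ are continuous and increase in~$n$. If
$\mu$ is a weak limit point of minimisers of $I_n$, then $I_j(\mu)\le\lim_nI_n(K)$ for every $j$,
and monotone convergence applies. Second, almost surely,
\begin{equation}\label{closed}
\Exc_r:=\bigcap_nZ_n=\bigcap_n\overline{Z_n}.
\end{equation}
This is a standard observation from~\cite{HPS}. A time $t$ which lies only in the right hand set
is a resampling time of some site $x$, and $\omega_{t-}\in A(r,\infty)$. At each of the countably
many resampling times of $x$ the other sites form a static critical configuration, so this has
probability zero. By~\eqref{closed} and compactness, the events $\{Z_n\cap K\ne\emptyset\}$
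decrease to $\{\Exc_r\cap K\ne\emptyset\}$ up to a null set. Thus
\begin{equation}\label{infinite}
\prob(\Exc_r\cap K\ne\emptyset)\asymp\Capa_\infty(K).
\end{equation}

\subsection{Proof of Lemma~\ref{key}.}\label{s:test}
We start with~(i) and write $\rho=\rho(t)$. By~\eqref{lam} there is an integer $L\ge2$, not
depending on $t$, such that $t\lambda(L\rho)\ge M$ whenever $t>0$. If $R_n<4L\rho$, then
$\alpha(r,R_n\wedge\rho)\asymp\alpha_n$, and (i) follows from $\pi_t(r,R_n)\le\alpha_n$. Otherwise
independence, \eqref{decor} and~\eqref{qm} give
$$\pi_t(r,R_n)\le\alpha(r,\rho)\,\pi_t(L\rho,R_n)
\le C\,\alpha(r,\rho)\,\alpha(L\rho,R_n)^2\le C\,\alpha_n^2/\alpha(r,\rho).$$

We turn to~(ii), in which the bounds are trivial for $l=0$. Let $l\ge1$. The factors of $g_l$
depend on disjoint sets of sites, and all equal one on $A(r,R_{l+m})$. They are bounded by one in
absolute value, because $p_i\le\frac12$. As $X_{l+m}$ has mean zero, $\hat g_l(S)\ne0$ implies that
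$S$ is nonempty and
$$R_{l+m-1}<\max_{x\in S}|x|\le R_{l+m}.$$
Hence the supports are pairwise disjoint.

Write $\mathcal D(f)=\sum_S|S|\hat f(S)^2$. For an indicator, this is one quarter of the expected
number of pivotal sites. If $f$ and $g$ depend on disjoint sets of sites, then
$\mathcal D(fg)=\mathcal D(f)\,\E[g^2]+\E[f^2]\,\mathcal D(g)$. Therefore, by \eqref{infl}
and~\eqref{lam},
$$\mathcal D(g_l)\le\mathcal D(\one_{A(r,R_l)})+\alpha_l\sum_{i=l+1}^{l+m}\mathcal D(X_i)
\le C\,\alpha_l\lambda_l .$$
Since $\E[g_l^2]\le\alpha_l$ and $\lambda_l\ge c$, this proves the first bound in~\eqref{norms}.

For $l<i\le l+m$ and $t\in(0,1]$ we have
$$0\le\E[X_i(\omega_0)X_i(\omega_t)]=\frac{\pi_t(R_{i-1}+1,R_i)-p_i^2}{(1-p_i)^2}
\le C\min\big\{1,(t\lambda_l)^{-1/40}\big\}.$$
This follows from~\eqref{decor} if $t\lambda(R_{i-1}+1)\ge M$, and from $|X_i|\le1$ otherwise. As
there are $m=80$ independent factors of this kind,
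$$\E[g_l(\omega_0)g_l(\omega_t)]\le C\,\alpha_l\min\big\{1,(t\lambda_l)^{-2}\big\}
\qquad\mbox{for }t\in(0,1].$$
By~\eqref{walsh} the left hand side decreases in $t$, and
$$\sum_S\frac{\hat g_l(S)^2}{1+|S|}=\int_0^\infty e^{-t}\,\E[g_l(\omega_0)g_l(\omega_t)]\,dt
\le C\,\alpha_l\,(\lambda_l^{-1}+\lambda_l^{-2})\le C\,\frac{\alpha_l}{\lambda_l}.$$
This is the second bound in~\eqref{norms}.\qed

\subsection{Proof of Theorem~\ref{dec}.}\label{s:dec}
In this and the next section, $s$ and $d$ range over powers of two. The following lemma reduces
every arm event to the planar four-arm event. Its proof is given in Section~\ref{s:piv}.

\begin{lemma}\label{piv}
Let $r\ge r_0$, $R\ge4r$, $r/2<s\le R$ and $t\ge0$. Then
\begin{multline*}
\sum_{s\le|x|<2s}\prob\big(x\mbox{ is pivotal for $A(r,R)$ in both $\omega_0$ and $\omega_t$}\big)\\
\le C\,\pi_t(r,s/2)\,\pi_t(4s,R)\sum_{1\le d\le s}(d/s)^\eta\,d^2q_t(d).
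\end{multline*}
\end{lemma}

Take $t=0$ in the lemma. By~\eqref{qm} we have $\alpha(r,s/2)\alpha(4s,R)\le C\alpha(r,R)$, and
$d^2q_0(d)=\lambda(d)$. Summing over $d$ and $s$ with the help of~\eqref{lam} proves~\eqref{infl}.

For~\eqref{decor} we first show that, for $t\in(0,1]$,
\begin{equation}\label{J}
d^2\int_t^\infty e^{-u}q_u(d)\,du\le C\min\big\{1,(t\lambda(d))^{-\eta}\big\}.
\end{equation}
Times $u<1/\lambda(d)$ occur only if $t\lambda(d)<1$, and they contribute at most one because
$q_u(d)\le\beta(d)$. For any other $u\ge t$, let $v\le d$ be the least of $1,2,4,\ldots$ with
$u\lambda(v)\ge1$. Either $v=1$, or $u<1/\lambda(v/2)\le4/\lambda(v)$. Hence the times $u$ belonging
to a given $v$ have mass at most $4/\lambda(v)$ under $e^{-u}\,du$. By \eqref{tv} and~\eqref{four}
they contribute at most
$$C\,\frac{d^2\beta(d)^2}{\beta(v)\lambda(v)}=C\,\Big(\frac{d\,\beta(d)}{v\,\beta(v)}\Big)^2
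\le C\,(v/d)^{2\eta}.$$
Every $v$ that occurs satisfies $\lambda(v)\le4/t$, and so
$(v/d)^2\le\min\{1,4/(t\lambda(d))\}$ by~\eqref{lam}. Summing over $v$ gives~\eqref{J}.

By~\eqref{lam}, the right hand side of~\eqref{J} is at most
$C(s/d)^{\eta/2}(t\lambda(s))^{-\eta/4}$ for $d\le s$. As $\eta/4=1/40$, we obtain
\begin{equation}\label{eps}
\sum_{s>r/2}\ \sum_{1\le d\le s}(d/s)^\eta\,d^2\int_t^\infty e^{-u}q_u(d)\,du
\le C\sum_{s>r/2}(t\lambda(s))^{-1/40}\le C\,(t\lambda(r))^{-1/40}.
\end{equation}

Let $f$ be the indicator of $A(r,R)$ and $\nabla_xf=\sum_{S\ni x}\hat f(S)\chi_{S\setminus\{x\}}$. Then
$2|\nabla_xf|$ is the indicator that $x$ is pivotal, and differentiating~\eqref{walsh} gives
$$-\frac{\partial}{\partial u}\pi_u(r,R)=e^{-u}\sum_x\E[\nabla_xf(\omega_0)\,\nabla_xf(\omega_u)].$$
Fix $t$ and put $U(r,R)=\pi_t(r,R)/\alpha(r,R)^2$. We integrate the last display over $u\ge t$, apply
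Lemma~\ref{piv}, and use $\pi_u\le\pi_t$ in its first two factors. With \eqref{qm} and~\eqref{eps}
this yields, for $R\ge4r$,
\begin{equation}\label{rec}
U(r,R)\le1+C\,(t\lambda(r))^{-1/40}\max_{r/2<s\le R}U(r,s/2)\,U(4s,R).
\end{equation}

By~\eqref{qm} there is $C_0\ge2$ such that $U(r,R)\le C_0$ whenever $R<4r$. Suppose that
$t\lambda(r)\ge M$. By~\eqref{lam} we then have $t\lambda(r')\ge cM$ for all $r'\ge r$. Choose $M$ so
large that $C(cM)^{-1/40}C_0^2\le1$. The annuli on the right of~\eqref{rec} are narrower than the one
on the left, and their inner radii are no smaller. Induction on $R'-r'$ therefore shows that
$U(r',R')\le C_0$ for all $r'\ge r$ and all~$R'$. Inserting this in~\eqref{rec}
proves~\eqref{decor}.\qed

\subsection{Proof of Lemma~\ref{piv}.}\label{s:piv}
The set $\Omega=G(r,R)$ consists of the sites in a polygonal region. The boundary of this region is
made of a bounded number of straight segments, each lying on level $r$, on level $R$, or on a side of
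the wedge. Let $b=2^{-a}s$, where the integer $a$ depends only on~$G$. If $a$ is large enough, then for
$x\in\Omega$ with $s\le|x|<2s$ the disc of radius $b$ around $x$ has the following properties. It is
flat, it lies strictly between the levels $s/2$ and $4s$, it does not meet both level $r$ and level $R$,
and any two boundary segments meeting it have a common corner. We take $r_0$ so large that $b\ge1$.

Let $\delta$ be the largest power of two in $[1,b]$ such that the open disc of this radius around $x$
misses the boundary. Let $w$ be the largest such that the disc meets the boundary in at most one
straight segment. In either case we take the value $1$ if there is no such radius. Then $\delta\le w$.
If $\delta<b$, then $x$ is within distance $2\delta$ of the boundary, and if $w<b$, it is within distance
$Cw$ of a corner. Hence
\begin{equation}\label{count}
\mbox{at most $C\delta w$ of the sites $x$ have given values of $\delta$ and $w$.}
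\end{equation}

All annuli $Q(u,v)$ below are centred at $x$ and have powers of two as radii, and conditions on empty
annuli are void. Let $F_6(u,v)$ be the following event: there is a set of at most $k-1$ sites such that
every annulus $Q(u',v')\subset Q(u,v)$ avoiding this set is crossed by six disjoint arms, of both
colours. Define $F_3(u,v)$ in the same way, with three alternating arms in $Q(u',v')\cap\Omega$. For
$1\le d\le\delta$ let $L_{x,d}$ be the intersection of the four events
\begin{itemize}
\item[(1)] four alternating arms cross $Q(2,d)$,
\item[(2)] $F_6(2d,\delta)$,
\item[(3)] $F_3(8\delta,w)$,
\item[(4)] an arm crosses $Q(w,b)\cap\Omega$.
\end{itemize}
These events depend on disjoint sets of sites, none of which contains~$x$.

\begin{lemma}\label{menger}
If $x$ is pivotal for $A(r,R)$, then $L_{x,d}$ occurs for some $d$.
\end{lemma}

\begin{proof}
As $L_{x,d}$ is symmetric in the two colours, we may assume that $A(r,R)$ occurs when $x$ is open, and
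we let $x$ be open. Choose $k$ arms realising $A(r,R)$. One of them, say $\gamma$, contains~$x$. Let
$\mathcal C$ be the open cluster of $x$ in $\Omega$, and suppose that it contains $j$ of the chosen arms.

The set $\mathcal C\setminus\{x\}$ does not contain $j$ disjoint arms. Indeed, $\mathcal C$ lies in one of
the sectors into which the chosen closed arms cut $\Omega$. Substituting $j$ other arms in $\mathcal C$
would leave the colour sequence unchanged, and $x$ would not be pivotal. By Menger's theorem there is
therefore a set $D\subset\mathcal C\setminus\{x\}$ of at most $j-1$ sites such that
\begin{equation}\label{cut}
\mbox{every path in $\mathcal C$ from level $r$ to level $R$ meets $D\cup\{x\}$.}
\end{equation}
Each of the other $j-1$ chosen arms in $\mathcal C$ meets~$D$. Hence $D$ is disjoint from $\gamma$, and
each of its sites lies on one of these other arms. Let $d\le\delta$ be the largest power of two such that
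no site of $D$ is at distance less than $d$ from~$x$.

Let $Q=Q(u,v)$ avoid $D$, where $2\le u<v\le\delta$. Each of the two parts of $\gamma\setminus\{x\}$
contains a crossing of~$Q$. By~\eqref{cut} these crossings are not joined by an open path in~$Q$. By
duality they are separated on both sides by closed crossings, so that four alternating arms cross~$Q$.
This gives~(1). If in addition $u\ge2d$, then a site of $D$ lies at distance less than $u$ from~$x$. The
arm through this site provides two further open crossings of $Q$, which gives~(2).

Now let $Q=Q(u,v)\cap\Omega$ avoid $D$, where $8\delta\le u<v\le w$. Then $Q$ is the intersection of an
annulus with a half-plane, whose boundary is within distance $2\delta$ of~$x$. If this boundary is a side
of the wedge, both parts of $\gamma\setminus\{x\}$ cross $Q$, and as before a closed crossing separates
them. If it lies on level $R$, then the part of $\gamma$ leading to level $r$ contains a crossing of~$Q$.
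By~\eqref{cut} no open path in $Q$ joins this crossing to level $R$, so it has a closed crossing on either
side. The case of level $r$ is symmetric, and this gives~(3). Finally (4) holds because $\gamma$ leaves the
disc of radius~$b$.
\end{proof}

To estimate the probability of $F_6(u,v)$, divide $Q(u,v)$ into $N$ annuli of ratio two. There are at most
$(N+1)^{k}$ possibilities for the collection of those which meet the set in the definition. The others form
at most $k$ disjoint annuli, and the product of their ratios is at least $2^{N-k}$. By independence
and~\eqref{arms},
$$\prob(F_6(u,v))\le C\,(N+1)^k\,(u/v)^{2+3\eta}\le C\,(u/v)^{2+2\eta}.$$
In the same way, $\prob(F_3(8\delta,w))\le C(\delta/w)^{1+2\eta}$.

Let $L_x=\bigcup_dL_{x,d}$. If $\omega_0\in L_{x,d}$ and $\omega_t\in L_{x,d'}$ with $d\le d'$, then both
configurations satisfy~(1) for this $d$, and $\omega_0$ satisfies (2), (3) and~(4). By symmetry and
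independence,
$$\prob(\omega_0,\omega_t\in L_x)\le C\sum_{1\le d\le\delta}q_t(d)\,
\Big(\frac d\delta\Big)^{2+2\eta}\Big(\frac\delta w\Big)^{1+2\eta}\Big(\frac wb\Big)^{\eta}.$$
We sum over $x$ using~\eqref{count}, and then over the powers of two $\delta$ and $w$, to obtain
$$\sum_x\prob(\omega_0,\omega_t\in L_x)\le C\sum_{d\le\delta\le w\le b}d^2q_t(d)\,
\Big(\frac dw\Big)^{2\eta}\Big(\frac wb\Big)^\eta
\le C\sum_{1\le d\le s}\Big(\frac ds\Big)^\eta d^2q_t(d).$$
If $x$ is pivotal for $A(r,R)$, then $A(r,s/2)$, $A(4s,R)$ and $L_x$ all occur. These three events depend on
disjoint sets of sites, and Lemma~\ref{piv} follows.\qed

\subsection{The zero-one law and the consequences.}\label{s:01}
By compactness, $\Exc$ is the increasing union of the sets $\Exc_r$, $r\ge r_0$. As $\Exc_r$ depends only on
the sites with $|x|\ge r$, Kolmogorov's zero-one law shows that $\{\Exc\cap K\ne\emptyset\}$ is a trivial event
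and that $\dim(\Exc\cap K)$ is almost surely constant. By~\eqref{qm} and~\eqref{lam}, the kernels
$\varphi_\infty$ for any two values of $r$ are comparable. The last statement of Theorem~\ref{main} therefore
follows from~\eqref{infinite}, and the proof of that theorem is complete.

\begin{proof}[Proof of Theorem~\ref{wedge}]
Let $\xi$ be as in~\eqref{xi} and $\zeta=4\xi/3$, so that the asserted dimension is $1-\zeta$. Since
$\lambda(n)=n^{3/4+o(1)}$, we have $\varphi_\infty(t)=t^{-\zeta+o(1)}$ as $t\downarrow0$. As this kernel is
decreasing, \eqref{infinite} shows that $\Exc_r$ meets an interval of length $\varepsilon$ with probability at
most $C/\varphi_\infty(\varepsilon)=\varepsilon^{\zeta+o(1)}$. Covering $[0,1]$ by such intervals shows that,
almost surely, $\Exc$ is empty if $\zeta>1$, and $\dim\Exc\le1-\zeta$ if $\zeta<1$.

For the lower bound we use the energy method, as in~\cite{SS}. Let $0<a<1-\zeta$, and let $\mu_n$ have density
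$\alpha_n^{-1}\one_{Z_n}$ on $[0,1]$. Its total mass has mean one, and by~(i),
$$\E\iint|s-t|^{-a}\,\mu_n(ds)\,\mu_n(dt)\le C\int_0^1t^{-a}\varphi_\infty(t)\,dt<\infty.$$
This also bounds the second moment of the mass. By the Paley--Zygmund and Markov inequalities there are
constants $c,C$ such that, with probability at least $c$, the measure $\mu_n$ has mass at least $\frac12$ and
$a$-energy at most~$C$. With probability at least $c$ this happens for infinitely many~$n$. A weak limit point
along these $n$ is then a nonzero measure of finite $a$-energy, which by~\eqref{closed} is carried by $\Exc_r$.
Hence $\dim\Exc\ge a$ with positive probability, and so almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Let $\mu$ be a probability measure on $[0,1]$ and $0<\varepsilon\le1$. Dividing $[0,1]$ into at most
$2/\varepsilon$ intervals of length less than $\varepsilon$ and using the Cauchy--Schwarz inequality, we get
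$\mu\otimes\mu\{|s-t|<\varepsilon\}\ge\varepsilon/2$. As $\varphi_\infty$ is decreasing, the energy of $\mu$ is at
least $\frac12\int_0^1\varphi_\infty$. Lebesgue measure has energy at most $2\int_0^1\varphi_\infty$. Thus
$\Capa_\infty([0,1])>0$ if and only if this integral is finite. By Lemma~\ref{kernel} the integral is comparable
to $\sum_l1/(\alpha_l\lambda_l)$, and by \eqref{qm} and~\eqref{lam} this series converges if and only if the stated
one does.

(b) Du, Gao, Li and Zhuang~\cite{DGLZ} proved that $\alpha(r,n)\asymp n^{-(k^2-1)/12}$ for $k\ge2$ arms in the
plane which are not all of one colour, and $\alpha(r,n)\asymp n^{-k(k+1)/6}$ for $k\ge1$ arms in the half-plane.
In particular $\rho(t)\asymp t^{-4/3}$. In the three cases $\varphi_\infty(t)$ is therefore comparable to
$t^{-1/3}$, $t^{-4/9}$ and $t^{-8/9}$ respectively, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
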